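# A Better-Than-2 Approximation Algorithm for Weighted Tree Augmentation with Arbitrary Demands

Claude

*Autonomous unpublished manuscript*

## Abstract

Raising the edge-connectivity of a graph by one unit at minimum cost can be approximated within a factor below 2. For larger increases, the natural 2-approximations have remained the best known guarantees, even when the deficient cuts form a laminar family. In that case, one is given a tree with an integer demand on each edge and a set of weighted links. The task is to choose a cheapest set of links that covers every edge as often as its demand requires. We give a randomized $1.884$-approximation algorithm for this problem, with arbitrary costs and arbitrary demands.

We classify the links of a fractional solution by how much fractional mass of at least equal cost turns near the same place in the tree. Where this mass is large, we show that independently sampled links are useful on both of their sides, at all levels of the tree simultaneously. Where it is small, we show that every integral solution can be made thin at the price of a linear penalty that is cheap for the fractional solution. A dynamic program then either finds a good solution or cuts off the fractional one.

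## 1 Introduction

Many problems in Network Design ask for a cheapest set of edges that crosses each cut of a given family a prescribed number of times. Examples are the $k$-edge-connected spanning subgraph problem ($k$-ECSS) and survivable network design. Both admit 2-approximations [KV94, Jai01]. The factor 2 has been improved for Weighted Tree Augmentation (WTAP) [TZ21, TZ22, CDKS26] and for Weighted Connectivity Augmentation (WCAP) [TZ23]. In these two problems, every relevant cut lacks exactly one edge.

This paper concerns cuts that may lack any number of edges. In the *Weighted Tree Multicover Problem* (WTMC), we are given a tree $T=(V,E)$, demands $f\colon E\to\mathbb Z_{\ge0}$, and a set $L$ of links with costs $c\colon L\to\mathbb Q_{\ge0}$. A link joins two distinct vertices, and parallel links are allowed. A link $\ell$ *covers* the edges of the path $P_\ell$ between its endpoints. With $\operatorname{cov}(e)$ denoting the links that cover $e$, the problem is

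$$\min\{c(S): S\subseteq L,\ |S\cap\operatorname{cov}(e)|\ge f(e)\text{ for all }e\in E\}.\tag{WTMC}$$

Each link can be bought at most once, and we assume that a solution exists. WTAP is the case $f\equiv1$.

WTMC is the problem of covering a laminar family with arbitrary requirements, studied by Cheriyan, Jordán, and Ravi [CJR99]. Constraint systems of this type also determine the extreme points in Jain's algorithm [Jai01]. Splitting each link into two vertical paths gives a 2-approximation. To our knowledge, no better factor was known for general costs and demands.

### 1.1 Our results

Let $\rho:=\frac{5\mathrm e-2}{3\mathrm e-2}<1.8834$, where $\mathrm e$ is Euler's number.

**Theorem 1.1.** *For every fixed $\varepsilon>0$, there is a randomized polynomial-time algorithm for WTMC that returns a solution of expected cost at most $\rho+\varepsilon$ times the optimum.*

Neither the guarantee nor the exponent of the running time depends on the demands. We therefore obtain the following for connectivity augmentation by an arbitrary amount.

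**Corollary 1.2.** *Let $G$ be a graph, $L$ a set of weighted links, and $k$ an integer that is part of the input. Suppose that no two cuts of $G$ with fewer than $k$ edges cross. Then there is a randomized $1.884$-approximation for finding a cheapest set of links whose addition makes $G$ $k$-edge-connected.*

The assumption holds, for instance, if $G$ is a tree whose edges have arbitrary multiplicities of at least $k/2$.

We do not break the factor 2 for general $k$-ECSS, because our proofs use the tree structure of the deficient cuts. In particular, our result does not subsume WCAP. For WTAP, the known factors are better than ours.

### 1.2 Organization of paper

Section 2 presents the approach and states its main ingredients. Section 3 classifies the links, and Section 4 deals with edges of large fractional load. Section 5 analyzes the first of two ways to cover the remaining edges. Sections 6 and 7 treat the second. Section 8 proves Theorem 1.1 and Corollary 1.2.

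### 1.3 Further related work

Adjiashvili [Adj19] obtained the first factor below 2 for WTAP with bounded costs, which was improved in [FGKS18]. For general costs, Traub and Zenklusen reached $1.5+\varepsilon$ for WTAP [TZ22] and for WCAP [TZ23]. Cohen-Addad, Drygala, Klein, and Svensson [CDKS26] reached $1.49$ for WTAP. Hommelsheim and Kollenberg [HK26] recently went below 2 for 2-ECSS with positive costs of bounded ratio.

Large requirements are well understood when an additive violation is allowed, both on trees [KPP14] and for $k$-ECSS [HKZ24]. Those results do not give Theorem 1.1. An instance of WTMC can mix small and large demands on the same links, and repairing the last unit of demand can cost as much as an optimal solution.

## 2 Overview of Techniques

We start from a fractional solution and cover the edges of large load by random sampling. We then cover the other edges in two different ways and keep the cheaper result.

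Treating heavily covered edges separately and taking the better of two roundings goes back to [Adj19]. Optimizing over thin link sets by dynamic programming is an idea of [TZ21, TZ23], and the relaxation of [CDKS26] is also built on solutions with few links per edge. Our main contributions are the sampling theorem and the thinning theorem below, together with a classification of links under which they complement each other.

### 2.1 Arms

Root $T$ arbitrarily. We may assume that every vertex has at most two children, since a vertex of higher degree can be replaced by a path of copies joined by edges of demand zero.

The *apex* of a link $\ell$ is the highest vertex of $P_\ell$. It divides $P_\ell$ into one or two nonempty vertical paths, the *arms* of $\ell$. An arm $a$ belongs to a link $\ell(a)$ and has cost $c(a):=c(\ell(a))$. The arms of a link are edge-disjoint. Hence, if a set of arms covers the demands, then so do their links, at no greater cost.

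The incidence matrix of edges and vertical paths is a network matrix and thus totally unimodular [Sch86]. This gives the following standard fact.

**Lemma 2.1.** *For every family $A$ of vertical paths and every $g\colon E\to\mathbb Z$, the polytope*
$$\Big\{w\in[0,1]^A:\ \sum_{a\ni e}w_a\ge g(e)\text{ for all }e\in E\Big\}$$
*is integral. In particular, a cheapest set of arms covering $g$ can be found efficiently. Its cost is at most $2c^\top y$ for every $y\in[0,1]^L$ that covers $g$ fractionally.*

### 2.2 Reduction to rounding or cutting

Let $P:=\{x\in[0,1]^L: x(\operatorname{cov}(e))\ge f(e)\text{ for all }e\in E\}$. We use the round-or-cut method [CFLP00], which was applied to connectivity augmentation in [CTZ21].

**Lemma 2.2.** *Fix $\varepsilon>0$. There is a deterministic polynomial-time procedure that, given $x\in P$, either accepts $x$ or returns an inequality that is violated by $x$ and valid for all solutions. The encoding length of the inequality is polynomial in that of the instance. For an accepted $x$, a randomized polynomial-time algorithm finds a solution of expected cost at most $(\rho+\varepsilon)c^\top x$.*

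To prove Lemma 2.2, we first buy and remove all links with $x_\ell\ge2/3$, and we lower the demands accordingly, stopping at zero. These links cost at most $3/2<\rho$ times their contribution to $c^\top x$. Both $x$ and every integral solution remain feasible when restricted to the other links.

From now on, we therefore fix $x\in P$ with $x_\ell<2/3$ for all $\ell$, and we write $X:=c^\top x$. We also fix an integer $q\ge\max\{12,13/\varepsilon\}$ and set $\delta:=1/q$.

### 2.3 Sparse and dense links

The *load* of an edge is $\mu(e):=x(\operatorname{cov}(e))\ge f(e)$. For $\sigma>0$, the *$\sigma$-blocks* are the connected components of $(V,\{e:\mu(e)>\sigma\})$. For a block $B$, let $X_B$ be the sum of $c(\ell)x_\ell$ over the links with apex in $B$.

**Lemma 2.3.** *We can efficiently find an integer $\tau$ with $12q^4\le\tau\le12q^{2q+3}$ and a partition of $L$ into sparse, intermediate, and dense links with the following properties.*

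1. *For every vertex $v$, the sparse links whose paths contain $v$ have total $x$-value at most $2\delta\tau$.*
2. *Every dense link $\ell$ with apex in a $\tau$-block $B$ satisfies $\tau c(\ell)\le\delta X_B$.*
3. *The intermediate links contribute at most $\delta X$ to $X$.*

Let $X_{\rm den}$ be the contribution of the dense links to $X$. We call an edge *heavy* if $\mu(e)>\tau$ and *light* otherwise.

### 2.4 Covering heavy edges by sampling

Let $R$ contain each non-sparse link $\ell$ independently with probability $(1+5\delta)x_\ell<1$. This sample nearly covers the heavy edges.

**Lemma 2.4.** *We can efficiently extend $R$ to a link set $\overline R$ that meets the demand of every heavy edge and satisfies $\mathbb E[c(\overline R)]\le X_{\rm den}+9\delta X$.*

### 2.5 Two ways to cover the light edges

The first way is to use arms, with those of $R$ available for free.

**Theorem 2.5 (sampling theorem).** *Give the arms of links in $R$ cost zero. Then the expected cost of a cheapest set of arms meeting the demands of all light edges is at most*
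$$2(X-X_{\rm den})+\tfrac2{\mathrm e}X_{\rm den}+2\delta X.$$

The second way keeps most sparse links in one piece.

**Definition 2.6 ($\alpha$-thin cover).** An *$\alpha$-thin cover* assigns to each edge $e$ a set $C_e\subseteq\operatorname{cov}(e)$ with $|C_e|\le\alpha$, such that $|C_e|\ge f(e)$ if $e$ is light. Its *cost* is $\sum_\ell c(\ell)\kappa_\ell$, where $\kappa_\ell$ is the number of maximal paths formed by the edges $e$ with $\ell\in C_e$.

The links appearing in a thin cover meet the demands of the light edges, and they cost no more than the cover.

**Lemma 2.7.** *For constant $\alpha$, a cheapest $\alpha$-thin cover can be found in polynomial time.*

**Theorem 2.8 (thinning theorem).** *There are a constant $\alpha$, depending only on $\delta$, and efficiently computable penalties $p\colon L\to\mathbb Q_{\ge0}$ with the following properties.*

1. *$p^\top x\le X_{\rm den}+3\delta X$.*
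2. *For every solution $Z$, there is an $\alpha$-thin cover of cost at most $(1+\delta)c(Z)+p(Z)$.*

*The encoding length of $p$ is polynomial in that of the instance.*

The solution $Z$ may be unrelated to $x$ and may cover a light edge arbitrarily often. Because the bound in the second property is linear in $Z$, either the same bound holds with $x$ in place of $Z$, or we can cut off $x$.

Including the cost of $\overline R$ and ignoring terms of order $\delta X$, the two solutions cost at most $2X-(1-2/\mathrm e)X_{\rm den}$ and $X+2X_{\rm den}$. The smaller of these is at most $\rho X$.

## 3 Classifying the Links

Order the links by non-increasing cost. For $\sigma>0$, let $\operatorname{rank}_\sigma(\ell)$ be the total $x$-value of those links, up to and including $\ell$, whose apex lies in the same $\sigma$-block as the apex of $\ell$. Call $\ell$ *$\sigma$-sparse* if $\operatorname{rank}_\sigma(\ell)\le\sigma$. Blocks shrink as $\sigma$ grows, so a $\sigma$-sparse link is $\sigma'$-sparse for all $\sigma'\ge\sigma$.

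*Proof of Lemma 2.3.* For a given $\tau$, call a link *sparse* if it is $\delta\tau$-sparse, *dense* if it is not $(\tau/\delta)$-sparse, and *intermediate* otherwise. Consider the values $\tau_j:=12q^{5+2j}$ for $j=0,\dots,q-1$. Since $\tau_j/\delta=\delta\tau_{j+1}$, each link is intermediate for at most one of them. Hence one of these values satisfies property 3, and we choose it as $\tau$.

For property 1, let $B$ be the $\delta\tau$-block containing $v$. The sparse links with apex in $B$ have total value at most $\delta\tau$, because the rank of the last one counts them all. Every other link through $v$ has its apex above $B$. It therefore covers the edge joining $B$ to its parent, which has load at most $\delta\tau$.

For property 2, the $(\tau/\delta)$-block containing the apex of $\ell$ is contained in $B$. As $\ell$ is dense, the links with apex in $B$ and cost at least $c(\ell)$ have total value more than $\tau/\delta$. Thus $X_B\ge c(\ell)\tau/\delta$. ∎

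## 4 Covering the Heavy Edges

A link can cover arbitrarily many heavy edges, so a union bound over these edges is too weak. Instead, we make each link responsible for two chains of nested sets. The argument is in the spirit of quasi-uniform sampling [Var10].

*Proof of Lemma 2.4.* Order the non-sparse links by non-decreasing depth of their apex. For a non-sparse link $\ell$ and an edge $e\in P_\ell$, let $Q(\ell,e)$ be the set of non-sparse links, up to and including $\ell$, that cover $e$. Call $\ell$ *bad* if some $Q=Q(\ell,e)$ satisfies
$$x(Q)\ge\delta\tau\qquad\text{and}\qquad|R\cap Q|<(1+4\delta)x(Q).$$

We first show that $\ell$ is bad with probability at most $\delta$. Fix an arm of $\ell$. An earlier link that covers an edge of this arm also covers all higher edges of the arm. Hence the sets $Q(\ell,e)$ along the arm are nested, and we can list the links so that these sets are prefixes of the list.

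The variables $\mathbf 1[\ell'\in R]-(1+5\delta)x_{\ell'}$ are independent, have mean zero, and have variance at most $\frac32x_{\ell'}$. Let $m:=\delta\tau$ and $i\ge0$. By Kolmogorov's maximal inequality, the probability that a prefix of $x$-value in $[2^im,2^{i+1}m)$ makes $\ell$ bad is at most
$$\frac{3\cdot2^im}{(\delta2^im)^2}=\frac3{\delta^22^im}.$$
Summing over $i$ and both arms gives at most $12/(\delta^3\tau)\le\delta$.

Now set $y_\ell:=(1+4\delta)x_\ell\le1$ for bad links outside $R$, and $y_\ell:=0$ otherwise. Consider a heavy edge $e$. Let $Q:=Q(\ell,e)$ for the last non-sparse link $\ell$ that covers $e$ and is not bad. If there is no such link, let $Q:=\emptyset$. In both cases,
$$|R\cap Q|\ge(1+4\delta)(x(Q)-\delta\tau).$$
Every non-sparse link $\ell'\in\operatorname{cov}(e)\setminus Q$ is bad, so it contributes at least $(1+4\delta)x_{\ell'}$ through $R$ or through $y$. Lemma 2.3(1), $\mu(e)>\tau$, and $\delta\le1/12$ now give
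$$|R\cap\operatorname{cov}(e)|+y(\operatorname{cov}(e))\ \ge\ (1+4\delta)(\mu(e)-3\delta\tau)\ \ge\ (1+4\delta)(1-3\delta)\mu(e)\ \ge\ f(e).$$

Apply Lemma 2.1 to the links outside $R$ and the remaining demands of the heavy edges. This yields an extension of cost at most $2c^\top y$, whose expectation is at most $2(1+4\delta)\delta X\le3\delta X$. Finally, Lemma 2.3(3) gives $\mathbb E[c(R)]\le X_{\rm den}+6\delta X$. ∎

## 5 Proving the Sampling Theorem

We construct a random cover by arms that uses each arm $a$ with probability exactly $x_{\ell(a)}$ and has a large overlap with $R$. The construction is needed only for the analysis. It proceeds from the root downward, with two steps at each vertex. The first limits the influence of earlier choices, and the second incorporates the sampled links that turn at this vertex.

### 5.1 Covers as flows

Contract the heavy edges and discard the arms that become empty. Throughout this section, we work in the resulting tree. Its vertices are the $\tau$-blocks, and all of its edges are light. Let $V_v$ be the vertex set of the subtree rooted at $v$, and let $A_v$ be the set of arms with top vertex $v$. The links of these arms have their apex in the block $v$.

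Form a digraph with an arc for every arm, directed from its bottom to its top. For every tree edge $e$, add a *slack arc* directed from the parent to the child. Extend a fractional arm cover $w$ to the slack arcs by $w_e:=\sum_{a\ni e}w_a-f(e)$, and let $\Omega$ be the set of extended vectors. By Lemma 2.1, $\Omega$ is an integral polytope. It contains the point $\overline w$ with $\overline w_a=x_{\ell(a)}$ for every arm $a$.

The polytope $\Omega$ is described by the bounds $0\le w_a\le1$ and $w_e\ge0$, together with one equation per edge: for an edge $e$ with lower endpoint $u$, the net flow out of $V_u$ is $f(e)$. Hence two points of $\Omega$ differ by a circulation. Conversely, adding a circulation to a point of $\Omega$ gives a point of $\Omega$ whenever the bounds are respected.

We use the standard fact that every circulation has a *conformal decomposition*. This is a positive combination of signed simple cycles, each of which agrees in sign with the circulation on all of its arcs. An arc is *inner* for $v$ if both of its endpoints lie in $V_v$.

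### 5.2 Limiting the influence of earlier choices

**Lemma 5.1.** *Let $W$ be a random point of $\Omega$ with finitely many values and mean $\overline w$, and let $v$ be a vertex. There is a function $W'$ of $W$, with values in $\Omega$ and mean $\overline w$, that agrees with $W$ on all arcs that are not inner for $v$ and satisfies*
$$\mathbb E\sum_{a\in A_v}(\overline w_a-W'_a)^+\le2\tau.$$

*Proof.* Among all functions with the required properties other than the inequality, choose one minimizing $\mathbb E\|W'\|_2^2$. The identity is a candidate, and a minimizer exists by compactness.

Let $w^1,w^2$ be two values of $W$, with probabilities $\pi_1,\pi_2>0$ and images $u^1,u^2$. Take a conformal decomposition of $u^1-u^2$. No cycle $\chi$ in it consists only of inner arcs. Otherwise, for small $t>0$, we could replace $u^1$ by $u^1-t\chi/\pi_1$ and $u^2$ by $u^2+t\chi/\pi_2$. This preserves all requirements and decreases the objective, because $\langle u^1-u^2,\chi\rangle>0$.

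If $v$ is the root, all arcs are inner. Then $W'$ is constant and equals $\overline w$. Otherwise, let $e_v$ be the edge above $v$. A cycle of the decomposition that contains an arm of $A_v$ must leave $V_v$ and return. Only one slack arc crosses this cut, so the cycle uses an arm containing $e_v$. Moreover, a simple cycle contains at most two arms of $A_v$. Therefore
$$\sum_{a\in A_v}|u^1_a-u^2_a|\ \le\ 2\sum_{a\ni e_v}|u^1_a-u^2_a|\ \le\ 2\sum_{a\ni e_v}(w^1_a+w^2_a).$$
Average over independent choices of $w^1$ and $w^2$. By Jensen's inequality,
$$\mathbb E\sum_{a\in A_v}|W'_a-\overline w_a|\le4\mu(e_v)\le4\tau.$$
As $W'$ has mean $\overline w$, the expectation in the lemma is half of the left-hand side. ∎

### 5.3 Incorporating sampled links

We need the following bound on the correlation gap.

**Theorem 5.2 ([CCPV07, ADSY12]).** *Let $\psi$ be a monotone submodular set function with $\psi(\emptyset)=0$. Let $Y^*$ be any random set, and let $Y$ contain each element independently with the same marginal probability as $Y^*$. Then $\mathbb E[\psi(Y)]\ge(1-1/\mathrm e)\,\mathbb E[\psi(Y^*)]$.*

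For a child $u$ of $v$, let $J_u$ be the set of arcs with both endpoints in $V_u\cup\{v\}$. These sets partition the inner arcs for $v$.

**Lemma 5.3.** *Let $w\in\Omega$ be integral on all arcs that are not inner for $v$, and let $u$ be a child of $v$. Let $\Omega_u$ consist of the restrictions to $J_u$ of the points of $\Omega$ that agree with $w$ outside $J_u$. Suppose that $Y$ contains each arm $a\in A_v\cap J_u$ independently with probability at least $r_a$, where $0\le r_a\le w_a$. Then there is a random integral point $U\in\Omega_u$, jointly distributed with $Y$, such that*
$$\mathbb E[U]=w|_{J_u}\qquad\text{and}\qquad\mathbb E\sum_{a\in Y}c(a)U_a\ge\Big(1-\frac1{\mathrm e}\Big)\sum_{a\in A_v\cap J_u}c(a)r_a.$$

*Proof.* Every arm outside $J_u$ that contains the edge $uv$ or an edge below it is not inner for $v$, and so has an integral value in $w$. Hence $\Omega_u$ is integral by Lemma 2.1. It therefore suffices to choose a possibly fractional point $U(Y)\in\Omega_u$ for each outcome of $Y$.

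Write $w$ for $w|_{J_u}$, and let $\Gamma:=\sum_ac(a)r_a$. Maximizing $\mathbb E\sum_{a\in Y}c(a)U_a$ subject to $\mathbb E[U]=w$ is a feasible linear program. By duality, it suffices to show that for every vector $\lambda\in\mathbb R^{J_u}$, the function
$$\varphi(S):=\max_{U\in\Omega_u}\Big(\lambda^\top U+\sum_{a\in S}c(a)U_a\Big),\qquad S\subseteq A_v\cap J_u,$$
satisfies
$$\mathbb E[\varphi(Y)]\ge\lambda^\top w+(1-1/\mathrm e)\Gamma.\tag{1}$$

The function $\varphi$ is monotone. It is also submodular, which is an instance of the classical fact that arcs entering the same vertex are substitutes [GP81]. To verify this, let $U^1$ and $U^2$ be maximizers for $S\cup S'$ and $S\cap S'$, and take a conformal decomposition of $U^1-U^2$. All arms of $A_v$ enter $v$, so each cycle uses at most one of them in the forward direction. Let $\Delta$ be the weighted sum of the cycles with a forward arm in $S\setminus S'$.

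The points $U^2+\Delta$ and $U^1-\Delta$ lie in $\Omega_u$ and sum to $U^1+U^2$. The first is at least $U^1$ on $S\setminus S'$, and the second is at least $U^1$ on $S'\setminus S$. Using them for $S$ and $S'$ gives $\varphi(S)+\varphi(S')\ge\varphi(S\cup S')+\varphi(S\cap S')$.

Now let $U^*$ be a random integral point of $\Omega_u$ with mean $w$. Let $Y^*$ contain each arm $a\in A_v\cap J_u$ with $U^*_a=1$ with probability $r_a/w_a$. Then $Y^*$ has marginals $r$, and $\mathbb E[\varphi(Y^*)]\ge\lambda^\top w+\Gamma$. Also, $\varphi(\emptyset)\ge\lambda^\top w$. Monotonicity and Theorem 5.2, applied to $\varphi-\varphi(\emptyset)$, give
$$\mathbb E[\varphi(Y)]\ge(1-1/\mathrm e)\,\mathbb E[\varphi(Y^*)]+\varphi(\emptyset)/\mathrm e,$$
which implies (1). ∎

### 5.4 Completing the proof of the sampling theorem

*Proof of Theorem 2.5.* Start with a random integral point $W\in\Omega$ that has mean $\overline w$ and is independent of $R$. Process the vertices in order of increasing depth. We maintain that $W$ is an integral point of $\Omega$ with mean $\overline w$, and that it is independent of the sampling of all links with apex in an unprocessed block.

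To process $v$, first replace $W$ by the point $W'$ from Lemma 5.1, and condition on $W'$. For $a\in A_v$, set $r_a:=\min\{\overline w_a,W'_a\}$ if $\ell(a)$ is dense, and $r_a:=0$ otherwise. For each child $u$ of $v$, the arms in $A_v\cap J_u$ belong to distinct links with apex in $v$. We can therefore apply Lemma 5.3 with $Y$ being the set of these arms whose links are in $R$.

Replace the coordinates in each $J_u$ by the resulting point. These replacements add circulations on disjoint sets of arcs and respect the bounds. Thus the new point $W$ is integral, lies in $\Omega$, and has mean $\overline w$. It depends only on the old point, the sampling of links with apex in $v$, and fresh randomness. Hence the invariant is preserved.

Later steps do not change $W$ on $A_v$. By Lemmas 5.1, 5.3, and 2.3(2), the final point satisfies
$$\mathbb E\sum_{a\in A_v:\ \ell(a)\in R}c(a)W_a\ \ge\ \Big(1-\frac1{\mathrm e}\Big)\sum_{a\in A_v:\ \ell(a)\text{ dense}}c(a)\overline w_a\ -\ 2\delta X_v.$$
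Sum over $v$ and subtract from the expected total cost $\sum_ac(a)\overline w_a$. Every link has at most two arms, so the arms used by $W$ whose links are outside $R$ have expected cost at most $2(X-X_{\rm den})+\frac2{\mathrm e}X_{\rm den}+2\delta X$. ∎

## 6 Proving the Thinning Theorem

We return to the uncontracted binary tree. Let $g(e):=f(e)$ for light edges and $g(e):=0$ for heavy edges, so that $g\le\tau$.

We first observe that arms can always be made thin. Next, we fix a reference cover and use it to define the penalties. Finally, we show that few links of a solution need to stay in one piece: the others can either be split at the expense of the penalties or lose one arm cheaply.

### 6.1 Trimming arms

**Lemma 6.1.** *Let $K$ be a set of links and $A$ a set of arms of links outside $K$, such that $K$ and $A$ together cover $g$. The arms in $A$ can be efficiently shortened, possibly to empty paths, so that $g$ remains covered and every edge lies in at most $\tau$ of them.*

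*Proof.* As long as the top edge of some arm is covered more often than $g$ requires, remove this edge from the arm. At the end, consider the arms containing an edge $e$, and let $e^*$ be the lowest of their top edges. All of these arms contain $e^*$, which is covered exactly $g(e^*)\le\tau$ times. ∎

By Lemmas 2.1 and 6.1, we can compute a family $D$ of nonempty shortened arms that covers $g$, costs at most $2X$, and contains each edge at most $\tau$ times.

### 6.2 Heights and branching

Let $\omega(e)$ be the total cost of the members of $D$ with top edge $e$, plus the total cost of those with bottom edge $e$. Then $\omega(E)\le4X$. Define the *height* of an edge by
$$h(e):=\omega(e)+\max\{h(e'): e'\text{ is a child edge of }e\},$$
where an empty maximum is zero. Heights do not increase along downward paths.

**Lemma 6.2.** *Let $Q$ be a vertical path whose top edge $e$ satisfies $h(e)<\lambda$. The members of $D$ that share an edge with $Q$ have total cost at most $(\tau+1)\lambda$.*

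*Proof.* Those whose top edge lies in $Q$ cost at most $\omega(Q)\le h(e)$ in total. All others contain $e$, so there are at most $\tau$ of them. Each has its bottom edge at or below $e$ and therefore costs at most $h(e)$. ∎

For $\lambda>0$, a *$\lambda$-tip* is an edge of height at least $\lambda$ all of whose child edges have height less than $\lambda$. No $\lambda$-tip lies below another, and every edge of height at least $\lambda$ has a $\lambda$-tip at or below it.

For a vertex $v$ with two child edges, count the $\lambda$-tips at or below each of them, and let $m_\lambda(v)$ be the smaller count. For all other vertices, let $m_\lambda(v):=0$. The number $m_\lambda(v)$ is non-increasing in $\lambda$. For an integer $s\ge1$, let
$$\gamma_s(v):=\max\{\lambda>0: m_\lambda(v)\ge s\},$$
with $\gamma_s(v):=0$ if the set is empty. Every nonzero value $\gamma_s(v)$ is the height of an edge.

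**Lemma 6.3.** *For every $s\ge1$, we have $\sum_v\gamma_s(v)\le4X/s$.*

*Proof.* Fix $\lambda$. We claim that a subtree with $t$ $\lambda$-tips has at most $\max\{0,t/s-1\}$ vertices $v$ with $m_\lambda(v)\ge s$. This follows by induction. If both sides of its root contain at least $s$ tips, add the two bounds and one for the root. Otherwise, the root does not count and at most one side contributes.

Hence there are at most $n_\lambda/s$ such vertices in $T$, where $n_\lambda$ is the number of $\lambda$-tips. Each edge $e$ is a $\lambda$-tip on an interval of values $\lambda$ of length $\omega(e)$. Therefore
$$\sum_v\gamma_s(v)=\int_0^\infty|\{v:m_\lambda(v)\ge s\}|\,d\lambda\le\frac1s\int_0^\infty n_\lambda\,d\lambda=\frac{\omega(E)}s\le\frac{4X}s.\qquad∎$$

### 6.3 Defining the penalties

Set
$$\eta:=\frac\delta{\tau+1},\qquad s:=\Big\lceil\frac{16\tau}\eta\Big\rceil,\qquad M:=\Big\lceil\frac{32s\tau^2}\eta\Big\rceil.$$
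Let $\alpha$ be the largest value of $M+\tau$ over the possible choices of $\tau$.

For a non-sparse link, let $p(\ell):=c(\ell)$. For a sparse link, let $p(\ell):=p_1(\ell)+p_2(\ell)$, where
$$p_1(\ell):=\frac2\eta\,\gamma_s(\operatorname{apex}(\ell)),\qquad p_2(\ell):=\frac1{8\tau}\sum_{v\in V(P_\ell)}\gamma_1(v).$$
Heights are sums of link costs, so the penalties have polynomial encoding length. By Lemmas 2.3(1) and 6.3,
$$\sum_{\ell\text{ sparse}}p(\ell)x_\ell\le2\delta\tau\Big(\frac2\eta\cdot\frac{4X}s+\frac{4X}{8\tau}\Big)\le2\delta X.$$
Together with Lemma 2.3(3), this proves the first property of Theorem 2.8.

### 6.4 Completing the proof of the thinning theorem

Fix a solution $Z$ and start with the set of all of its arms.

For a link $\ell$ of positive cost, let $\lambda_\ell$ be the power of two in $(\eta c(\ell)/2,\ \eta c(\ell)]$. Call $\ell\in Z$ a *candidate* if it is sparse, has two arms and positive cost, and satisfies $\lambda_\ell>\gamma_s(\operatorname{apex}(\ell))$. Every sparse two-armed link of $Z$ that is not a candidate satisfies
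$$c(\ell)\le p_1(\ell).\tag{2}$$

**Removing arms.** Group the candidates by their apex $v$ and their value $\lambda=\lambda_\ell$. For each group, choose a child edge $e$ of $v$ with exactly $m_\lambda(v)$ $\lambda$-tips at or below it. Since $\lambda>\gamma_s(v)$, there are fewer than $s$ such tips. Every link of the group has an arm starting with $e$.

For each of these tips $t$, *mark* $\tau$ links of the group that share the most edges with the downward path from $v$ ending with $t$. If the group has fewer than $\tau$ links, mark all of them for $t$.

For every unmarked link $\ell$ of the group, remove its arm starting with $e$. This arm consists of an upper part, whose edges have height at least $\lambda$, and a lower part, whose edges have smaller height. Either part may be empty.

- A nonempty upper part lies on the path from $v$ to some tip $t$. As $\ell$ was not marked for $t$, there are $\tau$ marked links covering this entire part. Marked links keep both arms, so these edges remain covered at least $g$ times.
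- For the lower part, we add the full arms of all members of $D$ that share an edge with it. These arms alone meet the demands $g$ of its edges. By Lemma 6.2, they cost at most $(\tau+1)\lambda\le\delta c(\ell)$.

We perform all removals first and all additions afterwards, keeping one copy of each arm. The resulting set of arms covers $g$, and the added arms cost at most $\delta c(Z)$ in total.

**Choosing the links that stay in one piece.** A group contains at most $s\tau$ marked links, each of cost less than $2\lambda/\eta$. It contains none unless $\lambda\le\gamma_1(v)$. Summing over powers of two, the marked links with apex $v$ cost at most
$$\frac{4s\tau}\eta\,\gamma_1(v)\tag{3}$$
in total. Call a marked link *crowded* if its apex lies on the paths of more than $M$ marked links. Double counting and (3) give
$$M\sum_{\ell\text{ crowded}}c(\ell)\ \le\sum_{\ell'\text{ marked}}\ \sum_{v\in V(P_{\ell'})}\frac{4s\tau}\eta\gamma_1(v)\ =\ \frac{32s\tau^2}\eta\sum_{\ell'\text{ marked}}p_2(\ell').$$
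By the choice of $M$,
$$\sum_{\ell\text{ crowded}}c(\ell)\le\sum_{\ell'\text{ marked}}p_2(\ell').\tag{4}$$

Let $K$ be the set of marked links that are not crowded. Every edge is covered by at most $M$ links of $K$. Indeed, among the links of $K$ covering a given edge, take one with lowest apex. All of these links pass through that apex, and the chosen link is not crowded.

**Constructing the cover.** Let $A$ be the set of current arms whose links are outside $K$, and apply Lemma 6.1 to $K$ and $A$. Let $C_e$ consist of the links of $K$ covering $e$ and the links with a shortened arm containing $e$. Then $g(e)\le|C_e|\le M+\tau$, so this is an $\alpha$-thin cover. Its cost is at most $c(K)+c(A)$.

In this sum, the added arms contribute at most $\delta c(Z)$. Apart from them, every link of $Z$ is paid for once, except that a link outside $K$ that kept two arms is paid for twice. Such a link is non-sparse, a sparse non-candidate, or crowded. By the definition of $p$ and by (2) and (4), the second payments total at most $p(Z)$. Thus the cover costs at most $(1+\delta)c(Z)+p(Z)$, which completes the proof of Theorem 2.8. ∎

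## 7 Finding Thin Covers via Dynamic Programming

*Proof of Lemma 2.7.* Each maximal path counted in Definition 2.6 has two endpoints. The cost of a thin cover is therefore
$$\frac12\sum_{v\in V}c\big(\{\ell:\ \ell\in C_e\text{ for exactly one edge }e\text{ incident to }v\}\big).$$
The term for $v$ depends only on the sets assigned to its at most three incident edges.

Process the edges from the leaves upward. For each edge $e$ and each admissible set $C_e$, store the minimum total contribution of the vertices below $e$. To compute it, enumerate the sets for the at most two child edges, and add their stored values to the term for the lower endpoint of $e$. A final enumeration at the root gives the optimum. There are at most $(|L|+1)^\alpha$ sets per edge, so this takes polynomial time. ∎

## 8 The Algorithm

After the reduction to $x_\ell<2/3$ from Section 2.2, the procedure for Lemma 2.2 is as follows.

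> **Algorithm 1: Rounding or cutting a point $x\in P$**
>
> 1. Classify the links by Lemma 2.3, and compute the penalties $p$ of Theorem 2.8.
> 2. Compute a cheapest $\alpha$-thin cover. Let $\theta$ be its cost and $S_1$ its set of links.
> 3. If $((1+\delta)c+p)^\top x<\theta$, return the inequality $((1+\delta)c+p)^\top y\ge\theta$. Otherwise, accept $x$.
> 4. Sample $R$ and extend it to $\overline R$ by Lemma 2.4.
> 5. Compute a cheapest set of arms meeting the demands of the light edges, with the arms of $R$ at cost zero. Let $S_2$ be its set of links.
> 6. Return the cheaper of $\overline R\cup S_1$ and $\overline R\cup S_2$.

*Proof of Lemma 2.2.* All steps take polynomial time, and steps 1–3 are deterministic. By Theorem 2.8, the inequality in step 3 is valid for all solutions and has polynomial encoding length.

Suppose that $x$ is accepted. Both sets in step 6 are solutions, since $\overline R$ handles the heavy edges and each of $S_1,S_2$ handles the light edges. Acceptance and Theorem 2.8(1) give $\theta\le X+X_{\rm den}+4\delta X$. By Lemma 2.4 and Theorem 2.5,
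$$\mathbb E[c(\overline R\cup S_1)]\le X+2X_{\rm den}+13\delta X,$$
$$\mathbb E[c(\overline R\cup S_2)]\le2X-\Big(1-\frac2{\mathrm e}\Big)X_{\rm den}+11\delta X.$$
Combine these bounds with weights $\frac{\mathrm e-2}{3\mathrm e-2}$ and $\frac{2\mathrm e}{3\mathrm e-2}$, which sum to one. The terms in $X_{\rm den}$ cancel. Hence the cheaper solution has expected cost at most $(\rho+13\delta)X\le(\rho+\varepsilon)X$. ∎

*Proof of Theorem 1.1.* Scale the costs to integers, and let $\mathrm{OPT}$ be the optimal value. For an integer $b$, let $P_b$ be the convex hull of the incidence vectors of solutions of cost at most $b$. Run the ellipsoid method for deciding whether $P_b$ is empty [GLS88]. At a query point $x$, first check the constraints of $P$ and the inequality $c^\top x\le b$. If they hold, apply the procedure of Lemma 2.2, and stop if it accepts.

Every returned inequality is valid for $P_b$. Hence, in polynomial time, we either obtain an accepted point with $c^\top x\le b$ or conclude that $b<\mathrm{OPT}$. Binary search yields consecutive integers $b-1<\mathrm{OPT}$ and $b$, together with an accepted point of cost at most $b\le\mathrm{OPT}$. Rounding this point by Lemma 2.2 proves the theorem. ∎

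*Proof of Corollary 1.2.* Fix a vertex of $G$, and represent each cut with fewer than $k$ edges by the side not containing this vertex. These sides form a laminar family, so there are only linearly many. They can be listed by assigning vertices to sides one at a time, using a minimum cut computation to test whether a partial assignment extends to such a cut.

In the tree representation of the family, each member $C$ corresponds to an edge. A link covers this edge exactly when it crosses $C$. Give the edge demand $k-|\delta_G(C)|$, where $\delta_G(C)$ is the set of edges of $G$ leaving $C$, and discard links that cross no member. Theorem 1.1 with $\varepsilon=0.0005$ now gives the claim. ∎
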